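\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bbN}{\mathbb N}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[A division ring with J\'onsson multiplicative group]{A division ring whose multiplicative group is a J\'onsson group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct in ZFC a division ring of cardinality $\aleph_1$ in which every uncountable set of nonzero elements generates the whole multiplicative group, even as a semigroup. The centre can be any countable algebraically closed field, and the example can be made to contain any given countable division algebra over that field.
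\end{abstract}
\maketitle

\subsection*{Significance statement}
A division ring is a number system in which one can add, subtract, multiply and divide, although $xy$ need not equal $yx$. The real numbers and the quaternions are examples. In these systems many large sets are closed under multiplication, such as the positive reals or the quaternions of length one. We construct an uncountable division ring in which this never happens: every nonzero element is a product of elements taken from any prescribed uncountable set. The construction uses only the usual axioms of mathematics.

\section{Introduction}

A group of cardinality $\aleph_1$ is a \emph{J\'onsson group} if all of its proper subgroups are countable. Kurosh asked whether such groups exist, and Shelah constructed one in \cite{Shelah}. Po\'or and Rinot \cite{PoorRinot} later gave a ZFC example which is generated by each uncountable subset in a bounded number of steps. An abelian group cannot be J\'onsson, so neither can the multiplicative group of a field. We consider Kurosh's problem for the multiplicative group $D^*$ of a division ring $D$.

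We have not seen this form of the problem in print, but two weaker questions have been raised. One is whether there is an uncountable ring all of whose proper subrings are countable (see \cite{Coleman}). The other is whether $D^*$ can fail to have a maximal subgroup when $D$ is noncommutative (see \cite{AEMS,HazratWadsworth}). The J\'onsson property of $D^*$ asks for considerably more. In generating a subring one may use sums, whereas here only multiplicative relations are of use. A group without maximal subgroups, such as $\mathbb C^*$, may have many large proper subgroups.

The groups in \cite{Shelah,PoorRinot} are built from small cancellation quotients of amalgamated products. A division ring has no proper quotients, and each new generator brings with it all rational expressions in that generator, which must be controlled as well. We impose relations by forming coproducts, and control rational expressions through an isoperimetric inequality for their differentials. This gives the following.

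\begin{theorem}\label{T.main}
There is a division ring whose multiplicative group is a J\'onsson group of cardinality $\aleph_1$.
\end{theorem}

The theorem is proved in ZFC, in a more precise form.

\begin{theorem}\label{T.main+}
Let $k$ be a countable algebraically closed field and let $E$ be a countable division $k$-algebra. Then there is a division ring $D\supseteq E$ such that:
\begin{enumerate}
\item\label{I.1} $D$ has cardinality $\aleph_1$ and centre $k$.
\item\label{I.2} Every proper subsemigroup of $D^*$ is countable.
\item\label{I.3} Every proper normal subgroup of $D^*$ is central.
\end{enumerate}
\end{theorem}

Both weaker properties follow from \eqref{I.2}. The nonzero elements of a subring form a semigroup, and a countable subgroup of an uncountable group is never maximal.

Several ideas in the proof come from earlier work. Driving a transfinite sequence of amalgamations by a subadditive colouring together with a strong colouring is the method of \cite{PoorRinot}. The amalgams are Cohn's coproducts \cite{Cohn}. Lemma~\ref{L.free} is a version, with noncommutative coefficients, of the criterion of Mai, Speicher and Yin \cite{MSY} for generating a free field. Our hyperbolic bimodules imitate the relative isoperimetric inequality for groups \cite{Osin}.

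The field $k$ is fixed from now on. All division rings are $k$-algebras, all derivations are $k$-linear, and $k$ acts centrally on all bimodules. Without a subscript, $\otimes$ and $\dim$ are taken over $k$. If $U$ is a subset of a right vector space over $L$, then $UL$ is its span. Bars denote finite tuples, $F(\bar h)$ is the division ring generated by $F$ and $\bar h$, and $\langle\bar\rho\rangle$ is the sub-bimodule generated by $\bar\rho$.

\section{Extending division rings}

Our aim in this section is Lemma~\ref{L.onestep}, which describes a single step of the construction.

For division rings $F\subseteq L$, let $\Omega(L/F)$ be the kernel of the multiplication map $L\otimes_FL\to L$. Then $dy:=y\otimes1-1\otimes y$ is the universal derivation of $L$ vanishing on $F$, and $dy=0$ only when $y\in F$. If $X$ is a right $L$-space, then $X\otimes_L\Omega(L/F)$ is the kernel of $X\otimes_FL\to X$, and
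\begin{equation}\label{E.d}
x\otimes dy=xy\otimes1-x\otimes y .
\end{equation}
For $L\subseteq M$ and an $L$-bimodule $B$, put $B_M:=M\otimes_LB\otimes_LM$. Note that $\Omega(L/F)_M\subseteq\Omega(M/F)$.

Given $F\subseteq K$ and $F\subseteq L$, the ring coproduct of $K$ and $L$ over $F$ is a fir. By universally inverting its full matrices one obtains a division ring $M=K\circ_FL$ containing $K$ and $L$ (\cite[Chapters 4 and 5]{Cohn}). Two derivations from $K$ and $L$ into an $M$-bimodule $N$ which agree on $F$ have a unique common extension to $M$. Indeed, they define a homomorphism from the ring coproduct to the square-zero extension $M\ltimes N$, and this homomorphism inverts the full matrices. It follows that
\begin{equation}\label{E.coproduct}
\begin{gathered}
\Omega(M/F)=\Omega(K/F)_M\oplus\Omega(L/F)_M,\\
\Omega(M/K)=\Omega(L/F)_M,\qquad\Omega(M/L)=\Omega(K/F)_M .
\end{gathered}
\end{equation}

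Let $X$ be a right and $Y$ a left $L$-space. For $\xi=\sum x_i\otimes y_i\in X\otimes Y$ and an element $\beta$ of an $L$-bimodule $B$, write
\[
\xi*\beta:=\sum x_i\otimes\beta\otimes y_i\in X\otimes_LB\otimes_LY .
\]
Let $\supp\xi$ be the smallest $k$-subspace $S\subseteq X$ with $\xi\in S\otimes Y$. Its dimension $\|\xi\|$ is the rank of the tensor $\xi$. For tuples we put $\supp\bar\xi:=\sum\supp\xi_i$, $\|\bar\xi\|:=\sum\|\xi_i\|$ and $\bar\xi*\bar\beta:=\sum\xi_i*\beta_i$.

A tuple $\bar h$ in $L$ is \emph{free over} $F$ if $d\bar h$ is a basis of a free sub-bimodule of $\Omega(L/F)$. This means that $\bar\xi*d\bar h=0$ implies $\bar\xi=0$, and it does not depend on the ambient ring $L$.

\begin{lemma}\label{L.free}
If $\bar h$ and $\bar z$ have the same length and are free over $F$, then there is an $F$-isomorphism $F(\bar h)\to F(\bar z)$ taking $\bar h$ to $\bar z$.
\end{lemma}

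\begin{proof}
A division ring generated by a homomorphic image of a ring $R$ is determined by the set of square matrices over $R$ which become singular in it (\cite[Chapter 4]{Cohn}). By symmetry it therefore suffices to prove that $\rank A(\bar z)\le\rank A(\bar h)$ for each matrix $A$ over the ring obtained by freely adjoining $k$-central variables $\bar x$ to $F$, that is, variables which commute with $k$ and satisfy no other relations. After adding an identity block and applying elementary operations, we may assume that
\[
A=A_0+\sum_iP_ix_iQ_i ,
\]
where $A_0,P_i,Q_i$ are matrices over $F$, and $P_i$ has $s_i$ columns. We use induction on $\sum s_i$. If this is $0$ there is nothing to prove.

Let the rows of $U$ and the columns of $V$ span the left and right kernels of $A(\bar h)$. Differentiating $UA(\bar h)V=0$ gives $\sum_iUP_i(dh_i)Q_iV=0$. Fix $i$ with $s_i>0$. By freeness, $\sum_lUp_l\otimes q_lV=0$, where $p_l$ are the columns of $P_i$ and $q_l$ are the rows of $Q_i$. So either the $Up_l$ are linearly dependent over $k$, or $Q_iV=0$. After a change of basis in $k^{s_i}$ we can thus write $A=A'+px_iq$, where $A'$ has a smaller value of $\sum s_i$, and either $Up=0$ or $qV=0$.

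If $Up=0$, then $U$ annihilates the matrix $(A'(\bar h)\ \ p)$. By induction the left kernel of $(A'(\bar z)\ \ p)$ has dimension at least $\rank U$, and it is contained in the left kernel of $A(\bar z)$. The case $qV=0$ is symmetric.
\end{proof}

\begin{definition}
Let $B$ be an $L$-bimodule with a fixed finite generating tuple $\bar\beta$. For $\zeta\in X\otimes_LB\otimes_LY$ put
\[
|\zeta|:=\min\{\|\bar\xi\|:\zeta=\bar\xi*\bar\beta\}.
\]
\begin{enumerate}
\item A tuple $\bar\rho$ in $B$ is \emph{$R$-expanding} if $|\bar\xi*\bar\rho|\ge R\|\bar\xi\|$ for all $X$, $Y$ and $\bar\xi$. It is \emph{expanding} if this holds for some $R>0$.
\item $B$ is \emph{hyperbolic} if it is isomorphic to $B_0/\langle\bar\rho\rangle$, where $B_0$ is a finitely generated free bimodule and $\bar\rho$ is an expanding, possibly empty, tuple in $B_0$.
\item The \emph{gap} $g(\beta)$ of an element $\beta$ of any $L$-bimodule is the largest $\gamma\le1$ such that
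\[
\dim_L(U\otimes\beta)L\ge\gamma\dim U
\]
for every finite-dimensional $k$-subspace $U$ of a right $L$-space, and the mirror inequality holds for left $L$-spaces. For $y\in L\supseteq F$ we write $g(y/F)$ for the gap of $dy$ in $\Omega(L/F)$.
\end{enumerate}
\end{definition}

Taking $X=Y=L$ defines $|\beta|$ for $\beta\in B$, and $|\xi*\beta|\le|\beta|\,\|\xi\|$. Hence being expanding does not depend on the generators. In $B_M$ and in quotients of $B$ we use the images of the generators of $B$. Since $M$-spaces are $L$-spaces, passing from $B$ to $B_M$ preserves hyperbolicity and $R$-expanding tuples. It also leaves gaps unchanged, because every $L$-space embeds in an $M$-space. In particular $g(y/F)$ does not depend on the ambient ring. Bimodule homomorphisms cannot increase gaps. Finally, the triangle inequality gives
\begin{equation}\label{E.twostep}
(\bar\rho,\bar\sigma)\text{ is expanding in }B\iff
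\begin{cases}\bar\rho\text{ is expanding in }B,\text{ and}\\ \bar\sigma\text{ is expanding in }B/\langle\bar\rho\rangle.\end{cases}
\end{equation}

The next two proofs use an observation of Flanders \cite{Flanders}. If $\varphi,\psi$ are $k$-linear maps of finite rank and $\rank(\varphi+\lambda\psi)\le\rank\varphi$ for all $\lambda\in k$, then $\psi$ maps $\ker\varphi$ into the image of $\varphi$. (Otherwise some minor of $\varphi+\lambda\psi$ of size $\rank\varphi+1$ is a nonzero polynomial in $\lambda$.) Applying this to an element of maximal rank, we see that a linear space of tensors of rank at most $t$ in $X\otimes Y$ is contained in $W\otimes Y+X\otimes T$, for some $W$ and $T$ of dimension at most $t$.

\begin{lemma}\label{L.gap}
Every nonzero element of a hyperbolic bimodule has positive gap.
\end{lemma}

\begin{proof}
Let $B=(L\otimes L^N)/\langle\rho_1,\dots,\rho_m\rangle$ with $\bar\rho$ expanding. There is an integer $C\ge1$ such that
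\begin{equation}\label{E.iso}
\dim\supp\bar\eta\le C\dim\supp(\bar\eta*\bar\rho)
\end{equation}
for all $X$, $Y$ and $\bar\eta\in(X\otimes Y)^m$. Let $\beta\in B$ be nonzero, with a lift $\tilde\beta$. Choose a finite-dimensional $k$-space $Z\subseteq L$ such that $\tilde\beta$ and all $\rho_i$ lie in $Z\otimes L^N$. Let $U$ be a nonzero finite-dimensional $k$-subspace of a right $L$-space $X$, and put $\sigma:=\dim_L(U\otimes\beta)L\ge1$. By symmetry it is enough to bound $\dim U/\sigma$ in terms of $C$ and $\dim Z$.

Choose $u_1,\dots,u_\sigma\in U$ so that the $u_i\otimes\beta$ span $(U\otimes\beta)L$, and let $S_0:=\sum u_iZ$. There is then a $k$-linear map $\eta\colon U\to X\otimes L^m$ with
\[
\supp\bigl(u\tilde\beta-\eta(u)*\bar\rho\bigr)\subseteq S_0\qquad(u\in U).
\]
For a finite-dimensional $k$-space $S\subseteq X$, let $W(S)$ be the sum of the supports of all $\bar\eta\in X\otimes L^m$ with $\supp(\bar\eta*\bar\rho)\subseteq S$. Any $q$ such tuples can be regarded as a single tuple with $Y=L^q$, so \eqref{E.iso} gives $\dim W(S)\le C\dim S$. Choose $S\supseteq S_0$ maximizing the integer $\dim W(S)-2C\dim S$. Comparison with $S_0$ shows that $\dim S\le2\dim S_0$.

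For $u\in U$ we have $\supp\eta(u)\subseteq W(S+uZ)$. By the choice of $S$, the codimension of $W(S)$ in $W(S+uZ)$ is at most $t:=2C\dim Z$. Thus the images of the $\eta(u)$ in $(X/W(S))\otimes L^m$ all have rank at most $t$. By Flanders' observation,
\[
\eta(U)\subseteq W\otimes L^m+X\otimes T,\qquad\dim W\le C\dim S+t,\quad\dim T\le t,
\]
for suitable $W$ and $T$. Let $(\tau_l)$ be a basis of $T$, and put $\theta_l:=(1\otimes\tau_l)*\bar\rho$ and $S':=S+WZ$. For each $u\in U$ there are $x_l\in X$ such that $u\tilde\beta-\sum x_l\theta_l$ has support in $S'$.

The elements $\tilde\beta$ and $\theta_l$ lie in $Z\otimes T'$ for some $T'\subseteq L^N$ of dimension at most $(t+1)\dim Z$. Since the $\theta_l$ vanish in $B$ and $\tilde\beta$ does not, there is a left $L$-linear functional $\varphi$ on $L\otimes T'$ with $\varphi(\tilde\beta)=1$ and $\varphi(\theta_l)=0$. The induced map $X\otimes T'\to X$ sends $u\tilde\beta-\sum x_l\theta_l\in S'\otimes T'$ to $u$. Hence $\dim U\le\dim S'\dim T'$. As $\dim S\le2\sigma\dim Z$, this is a bound of the required form.
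\end{proof}

\begin{lemma}\label{L.estimates}
Let $\beta$ be an element of an $L$-bimodule $B$.
\begin{enumerate}
\item\label{I.bertini} If $g(\beta)\ge\gamma>0$, then every finite-dimensional $k$-subspace $U$ of a right $L$-space satisfies
\[
\gamma(\dim U-\dim_LUL)\le\dim_L(U\otimes\beta)L-\dim_LUL .
\]
\item\label{I.loss} If $B$ is finitely generated and $\bar\rho$ is $R$-expanding, then the image of $\beta$ in $B/\langle\bar\rho\rangle$ has gap at least $g(\beta)-|\beta|/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{I.bertini} Write $s=\dim U$, $a=\dim_LUL$ and $\sigma=\dim_L(U\otimes\beta)L$. We may assume $U\ne0$. We claim that if $a\ge2$, then $U\cap uL=ku$ for some nonzero $u\in U$.

Choose $u\neq0$ minimizing $\dim(U\cap uL)$, and suppose that $uc\in U$ with $c\in L$. Given $v\in U\setminus uL$, consider the maps $\varphi_\lambda(p,q):=q-\lambda p$ on the finite-dimensional space $\{(p,q)\in L^2:up+vq\in U\}$. The kernel of $\varphi_\lambda$ is isomorphic to $U\cap(u+\lambda v)L$, so $\varphi_0$ has maximal rank. Since $(c,0)\in\ker\varphi_0$, Flanders' observation shows that $c$ is in the image of $\varphi_0$. Thus $vc\in U+uL$. Right multiplication by $c$ therefore preserves the nonzero finite-dimensional $k$-space $(U+uL)/uL$. It has an eigenvector there, whence $c\in k$. This proves the claim.

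Dividing the ambient space by $uL$ lowers $s$ and $a$ by one, and $\sigma$ by at least one. After $a-1$ such steps, the definition of the gap gives $\gamma(s-a+1)\le\sigma-a+1$. Apply this to the direct sum of $n$ copies of $U$, divide by $n$, and let $n\to\infty$.

\eqref{I.loss} For $U\subseteq X$, let $q$ be the $L$-dimension of $(U\otimes\beta)L\cap(X\otimes_L\langle\bar\rho\rangle)$. Regard a basis of this space as one element $\zeta\in X\otimes_LB\otimes_LL^q$. Then $\zeta=\xi*\beta$ with $\|\xi\|\le\dim U$, and also $\zeta=\bar\eta*\bar\rho$ for some $\bar\eta$. The $q$ coordinates of $\zeta$ lie in $\sum_i(\supp\eta_i\otimes\rho_i)L$, so
\[
q\le\|\bar\eta\|\le|\zeta|/R\le|\beta|\dim U/R.
\]
The argument for left spaces is the same.
\end{proof}

We now produce expanding tuples from words. Everything rests on the first part of the following lemma.

\begin{lemma}\label{L.words}
Let $\beta$ be a nonzero element of a finitely generated $L$-bimodule $B$.
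\begin{enumerate}
\item\label{I.rank} If $x_1,\dots,x_n\in X$ and $y_1,\dots,y_n\in Y$ span $L$-spaces of dimensions at least $n-p$ and $n-q$, then $|\sum x_i\otimes\beta\otimes y_i|\ge n-p-q$.
\item\label{I.word} Let $L\subseteq M$, let $r\ge2$, and let $x,c_{ij}\in M^*$ for $i\le t$ and $j\le r$. Suppose that each of the tuples $(xc_{ij})_{i,j}$ and $(c_{ij}x)_{i,j}$ is free over $L$. Then the elements
\[
\rho_i:=\sum_{j=0}^r(xc_{i1}\cdots xc_{ij})\,\beta\,(c_{i,j+1}x\cdots c_{ir}x)\qquad(i\le t)
\]
form an $(r-1)$-expanding tuple in $B_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{I.rank} Suppose that the sum equals $\sum_{l\le N}x'_l\otimes\beta_l\otimes y'_l$ with $N<n-p-q$. Choose a set $I$ of at least $n-q$ indices such that $(y_i)_{i\in I}$ is independent over $L$. Since $N+q<n-p$, some $L$-linear functional $\varphi$ on $X$ kills all $x'_l$ and all $x_i$ with $i\notin I$, but does not kill every $x_i$. Then $\sum_{i\in I}\varphi(x_i)\beta\otimes y_i=0$ in $B\otimes_LY$, which is impossible.

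\eqref{I.word} Let $s=\|\bar\xi\|$. Then $\bar\xi*\bar\rho$ is a sum of $(r+1)s$ terms as in \eqref{I.rank}, whose left factors run through bases of the spaces
\[
U_{ij}:=(\supp\xi_i)\,xc_{i1}\cdots xc_{ij}\qquad(0\le j\le r).
\]
Let $V$ be their $L$-span. By \eqref{E.d}, the spaces $U_{i,j-1}\otimes d(xc_{ij})$ lie in $V\otimes_LM$. By freeness they span an $M$-space of dimension $rs$. Hence $\dim_LV\ge rs$. The same holds for the right factors, and \eqref{I.rank} applies with $p=q=s$.
\end{proof}

Suppose that $\Omega(L/F)$ is finitely generated. We say that subsemigroups $S_1,\dots,S_q$ of $L^*$ are \emph{jointly large over} $F$ if one can choose three elements from each so that the $3q$ differentials form an expanding tuple in $\Omega(L/F)$.

\begin{lemma}\label{L.deep}
Suppose that $S_1,\dots,S_q$ are jointly large over $F$. For all $t$ and $R$ one can choose $t$ elements from each $S_i$ so that the $tq$ differentials form an $R$-expanding tuple.
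\end{lemma}

\begin{proof}
Let $(u,v,v')$ be one of the given triples. It is free over $F$, hence over $k$. By Lewin's theorem \cite{Lewin}, the division ring generated by a free group $\Phi$ in a Malcev--Neumann series ring $k((\Phi))$ is the universal field of fractions of $k\Phi$. Derivations of $k\Phi$ extend to this field, so a basis of $\Phi$ is free over $k$. The same applies to subgroups of $\Phi$. By Lemma~\ref{L.free}, any words in $u,v,v'$ which freely generate a free group are therefore free over $k$.

Let $c_{ij}$, for $i\le t$ and $j\le r$, be distinct words of the form $v^n(v')^n$ with $n\ge1$. These freely generate a free group, and so does each of the families $(uc_{ij})$ and $(c_{ij}u)$. Put $w_i:=uc_{i1}uc_{i2}\cdots uc_{ir}u$. The coefficient of $du$ in $dw_i$ is the element $\rho_i\in L\otimes L$ given by Lemma~\ref{L.words}\eqref{I.word} for the extension $k\subseteq L$ and the element $1$ of the bimodule $k$. So the coefficient of $du$ in $\bar\xi*d\bar w$ has rank at least $(r-1)\|\bar\xi\|$. Do this for each triple. If the original tuple was $R_0$-expanding, the new one is $(r-1)R_0$-expanding, and $r$ is arbitrary.
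\end{proof}

The next lemma obtains a large semigroup from elements which need not be free. Given $F\subseteq K$ and $F\subseteq L$, call $(y,h,f_1,\dots,f_{3m})\in L\times K\times F^{3m}$ \emph{admissible} if for some $\gamma>0$ with $m>10/\gamma^2$ we have
\[
g(y/F)\ge\gamma,\qquad g(h/F)\ge\gamma,\qquad g\bigl(f_j/k(f_1,\dots,f_{j-1})\bigr)\ge\gamma\quad\text{for all }j .
\]

\begin{lemma}\label{L.twopieces}
Let $(y,h,\bar f)$ be admissible and let $M=K\circ_FL$. Put $t_j:=yf_jh$ and $w_i:=t_{(i-1)m+1}\cdots t_{im}$ for $i=1,2,3$. Let $B$ be a finitely generated quotient of $\Omega(L/F)$ in which $dy\ne0$. Then the image of $d\bar w$ under $\Omega(M/K)=\Omega(L/F)_M\to B_M$ is expanding.
\end{lemma}

\begin{proof}
Fix $M$-spaces $X,Y$ and $\bar\xi\in(X\otimes Y)^3$, and let $s=\|\bar\xi\|$. If $t_j$ is a factor of $w_i$, put $U_j:=(\supp\xi_i)\,t_{(i-1)m+1}\cdots t_{j-1}$. Since $f_j$ and $h$ lie in $K$, the element $\bar\xi*d\bar w$ is a sum of $ms$ terms $x\otimes dy\otimes x'$, in which $x$ runs through bases of the $U_j$. Put
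\[
A:=\sum_jU_j,\quad A':=\sum_jU_jyf_j,\quad a:=\dim_LAL,\quad a':=\dim_KA'K .
\]
We shall prove that
\begin{equation}\label{E.claim}
\min(a,a')\ge(m-5/\gamma^2)s .
\end{equation}

Each of $A$ and $A'h=\sum U_jt_j$ has codimension at most $s$ in their sum. Let $V:=AF+A'F+A'hF$, and note that $A'F=AyF$. Therefore
\[
\dim_LVL\le a+s,\qquad\dim_KVK\le a'+s .
\]
Let $N_L$ and $N_K$ be the kernels of $V\otimes_FL\to X$ and $V\otimes_FK\to X$. By \eqref{E.coproduct}, the subspaces $N_L\otimes_LM$ and $N_K\otimes_KM$ of $V\otimes_FM$ have zero intersection. So $\dim_LN_L+\dim_KN_K\le\dim_FV$, which gives
\[
\dim_LN_L\le\dim_KVK\le a'+s,\qquad\dim_KN_K\le\dim_LVL\le a+s .
\]
By \eqref{E.d} we have $A\otimes dy\subseteq N_L$ and $A'\otimes dh\subseteq N_K$, the differentials being taken over $F$. Apply Lemma~\ref{L.estimates}\eqref{I.bertini} to both and add the results:
\begin{equation}\label{E.defect}
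(\dim A-a)+(\dim A'-a')\le2s/\gamma .
\end{equation}

Let $N$ be the kernel of the surjection $\bigoplus_jU_jy\to A'$, $\bar u\mapsto\sum u_jf_j$. For $\bar u\in N$ put $\delta(\bar u):=\sum u_j\otimes df_j\in X\otimes_F\Omega(F/k)$. By \eqref{E.d}, $\delta(\bar u)=-\sum u_j\otimes f_j$ lies in the kernel of $Ay\otimes F\to X$. This kernel has $F$-dimension
\[
\dim A-\dim_FAyF\le\dim A-a\le2s/\gamma .
\]
On the other hand, filter $N$ by $N_j:=\{\bar u\in N:u_i=0\text{ for }i>j\}$. The map induced by $\Omega(F/k)\to\Omega(F/k(f_1,\dots,f_{j-1}))$ kills $\delta(N_{j-1})$, and sends $\delta(\bar u)$ to $u_j\otimes df_j$ for $\bar u\in N_j$. By admissibility,
\[
\dim_F\delta(N_j)F-\dim_F\delta(N_{j-1})F\ge\gamma\dim(N_j/N_{j-1}).
\]
Summing over $j$ gives $\dim N\le2s/\gamma^2$. Hence $\dim A'\ge ms-2s/\gamma^2$, and $\dim A\ge\dim A'-s$. Since $\gamma\le1$, these bounds and \eqref{E.defect} prove \eqref{E.claim}.

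The order in which the $f_j$ occur in the words was not used. We may thus apply \eqref{E.claim} to the opposite rings, with $(L,y)$ and $(K,h)$ interchanged. The bound on $a'$ then says that the right factors $x'$ also span an $L$-space of dimension at least $(m-5/\gamma^2)s$. Lemma~\ref{L.words}\eqref{I.rank} yields $|\bar\xi*d\bar w|\ge(m-10/\gamma^2)s$ in $X\otimes_LB\otimes_LY$.
\end{proof}

\begin{definition}
A \emph{list of promises} $\cP$ in $L$ consists of finitely many pairs $(y,\gamma)$, with $y\in L$ and $\gamma>0$, and a finite sequence of subsemigroups of $L^*$. An extension $F\subseteq L$ \emph{keeps} $\cP$ if:
\begin{enumerate}
\item $\Omega(L/F)$ is hyperbolic.
\item $g(y/F)>\gamma$ for each pair $(y,\gamma)$ of $\cP$.
\item The semigroups of $\cP$ are jointly large over $F$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L.onestep}
Let $K$ and $L$ be countable, and suppose that $F\subseteq K$ keeps $\cQ$ and $F\subseteq L$ keeps $\cP$. Then $K$ and $L$ embed over $F$ in a countable division ring $M$ such that $L\subseteq M$ keeps $\cQ$ and $K\subseteq M$ keeps $\cP$. Moreover, we can arrange either one of the following.
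\begin{enumerate}
\item\label{I.mark} For a given admissible $(y,h,\bar f)$, the extension $K\subseteq M$ keeps the list obtained by appending to $\cP$ the semigroup generated by $y,h,\bar f$.
\item\label{I.relation} For a given semigroup $S$ of $\cQ$ and given $x\in L\setminus F$ and $a\in F^*$, the element $a$ belongs to the semigroup generated by $S$ and $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E.coproduct}, $M=K\circ_FL$ satisfies the first assertion. Put $B:=\Omega(L/F)$. Given any $x\in L\setminus F$, we can choose the tuple $\bar u$ witnessing joint largeness for $\cP$ so that
\begin{equation}\label{E.survive}
dx\ne0\quad\text{in }B/\langle d\bar u\rangle .
\end{equation}
Indeed, $g(x/F)>0$ by Lemma~\ref{L.gap}. By Lemma~\ref{L.deep} we can make $d\bar u$ be $R$-expanding with $R>|dx|/g(x/F)$, and then Lemma~\ref{L.estimates}\eqref{I.loss} applies.

For \eqref{I.mark}, take $M=K\circ_FL$ and arrange \eqref{E.survive} for $y$. By Lemma~\ref{L.twopieces}, $d\bar w$ is expanding in $B_M/\langle d\bar u\rangle$. By \eqref{E.twostep}, $(d\bar u,d\bar w)$ is expanding in $B_M=\Omega(M/K)$, as required.

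For \eqref{I.relation} we use a different amalgam. Arrange \eqref{E.survive} for $x$, and choose $r\ge2$ such that $|dy|/(r-1)<g(y/F)-\gamma$ for all pairs $(y,\gamma)$ of $\cP$. By Lemmas~\ref{L.deep} and~\ref{L.estimates}\eqref{I.loss} there are $h_1,\dots,h_{r+1}\in S$ and a tuple $\bar v$, made of three elements from each semigroup of $\cQ$, such that:
\begin{enumerate}
\item[(a)] $(dh_1,\dots,dh_{r+1},d\bar v)$ is expanding in $\Omega(K/F)$.
\item[(b)] For each pair $(y,\gamma)$ of $\cQ$, the gap of $dy$ modulo $\langle dh_1,\dots,dh_{r+1}\rangle$ exceeds $\gamma$.
\end{enumerate}
Put $h':=ah_{r+1}^{-1}$. As $dh'=-h'(dh_{r+1})h_{r+1}^{-1}$, the tuple $(h_1,\dots,h_r,h')$ is free over $F$.

Let $L':=L\circ_kk(z_1)\circ_k\dots\circ_kk(z_r)$, with indeterminates $z_j$, and put
\[
w:=xz_1xz_2\cdots xz_rx .
\]
By \eqref{E.coproduct}, $\bar z$ is free over $L$, and $\Omega(L'/F)$ is the direct sum of $B_{L'}$ and the free bimodule on $d\bar z$. The component $\rho$ of $dw$ in $B_{L'}$ is the element of Lemma~\ref{L.words}\eqref{I.word} with $\beta=dx$ and $c_{1j}=z_j$. So $\rho$ is $(r-1)$-expanding, and $(\bar z,w)$ is free over $F$. By Lemma~\ref{L.free} we may identify $F(\bar z,w)\subseteq L'$ with $F':=F(h_1,\dots,h_r,h')\subseteq K$. Define
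\[
M:=K\circ_{F'}L' .
\]
In $M$ we have $xh_1xh_2\cdots xh_rxh_{r+1}=a$. It remains to check the promises.

First, $\Omega(M/K)=\Omega(L'/F')_M=B_M/\langle\rho\rangle$. This bimodule is hyperbolic by \eqref{E.twostep}, and the gaps promised by $\cP$ are kept by Lemma~\ref{L.estimates}\eqref{I.loss} and the choice of $r$. By \eqref{E.survive} and Lemma~\ref{L.words}\eqref{I.word}, $\rho$ is also expanding in $B_M/\langle d\bar u\rangle$. Using \eqref{E.twostep} twice, we see that $d\bar u$ is expanding in $B_M/\langle\rho\rangle$. Thus $K\subseteq M$ keeps $\cP$.

Second, a derivation of $M$ vanishing on $L$ amounts to a derivation of $K$ vanishing on $F$ and a derivation of $L'$ vanishing on $L$ which agree on $F'$. The latter derivation is determined by its values on $\bar z$, and these are arbitrary. Agreement on $\bar z$ fixes those values, and agreement on $w$ imposes one relation. Hence $\Omega(M/L)=\Omega(K/F)_M/\langle\rho'\rangle$, where
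\[
\rho'\in dh'+\langle dh_1,\dots,dh_r\rangle .
\]
By (a) and \eqref{E.twostep}, the tuple $(dh_1,\dots,dh_r,\rho',d\bar v)$ is expanding, and so is its subtuple $(\rho',d\bar v)$. Therefore $\Omega(M/L)$ is hyperbolic and $d\bar v$ is expanding in it. It maps onto $\Omega(K/F)_M/\langle dh_1,\dots,dh_{r+1}\rangle$, so the gaps promised by $\cQ$ are kept by (b).
\end{proof}

\section{Colourings and the construction}

We use two ZFC theorems of Todorcevic. The first provides a function $e$ from pairs $\alpha<\beta<\omega_1$ to the positive integers such that, whenever $\alpha<\beta<\delta$,
\begin{enumerate}
\item $e(\alpha,\delta)\ne e(\beta,\delta)$,
\item $e(\alpha,\delta)\le\max\{e(\alpha,\beta),e(\beta,\delta)\}$, and
\item $e(\alpha,\beta)\le\max\{e(\alpha,\delta),e(\beta,\delta)\}$.
\end{enumerate}
This is the function $\bar\rho$ of \cite[\S3.2]{Walks}. Put
\[
P(\beta,n):=\{\alpha<\beta:e(\alpha,\beta)\le n\}.
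\]
Then $P(\beta,0)$ is empty, $P(\beta,n)$ gains at most one element as $n$ increases by one, and
\begin{equation}\label{E.coherent}
P(\alpha,n)=P(\beta,n)\cap\alpha\qquad\text{for }\alpha\in P(\beta,n).
\end{equation}

The second theorem \cite{Partitioning} provides a colouring $c$ of pairs of countable ordinals by countably infinitely many colours, such that every colour occurs on the pairs from every uncountable set. The two functions can be used together.

\begin{lemma}\label{L.colour}
For every uncountable $I\subseteq\omega_1$, every colour $\tau$ and every $l\in\bbN$, there are $\alpha<\beta$ in $I$ with $c(\alpha,\beta)=\tau$ and $e(\alpha,\beta)>l$.
\end{lemma}

\begin{proof}
Since $|P(\beta,l)|\le l$, we can recursively divide $\omega_1$ into $l+1$ classes so that no $\beta$ is in the same class as a member of $P(\beta,l)$. One class meets $I$ in an uncountable set, and $\tau$ occurs on that set.
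\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main+}]
We build an increasing chain of countable division rings $D_\beta$, for $\beta<\omega_1$, with $D_0=E$ and with unions at limit ordinals. The ring $D_{\beta+1}$ will be the union of an increasing sequence $L_{\beta,n}$, $n\in\bbN$. Put
\[
K_{\beta,n}:=L_{\alpha,n}\quad\text{for }\alpha=\max P(\beta,n),
\]
and $K_{\beta,n}:=E$ if $P(\beta,n)$ is empty. We also define lists of promises $\cP_{\beta,n}$, each extending the previous one as $n$ increases, so that:
\begin{enumerate}
\item[(i)] $K_{\beta,n}\subseteq L_{\beta,n}$, and this extension keeps $\cP_{\beta,n}$.
\item[(ii)] If $P(\beta,n)=P(\beta,n-1)$, then $L_{\beta,n}=L_{\beta,n-1}$.
\item[(iii)] If $e(\alpha,\beta)=n$, then $L_{\beta,n-1}\subseteq L_{\beta,n}$ keeps $\cP_{\alpha,n}$.
\end{enumerate}

Each $L_{\beta,l}$ is enumerated when it is constructed, and we say that its $i$-th element has \emph{$\beta$-address} $(l,i)$. A \emph{task of the first kind} is a finite sequence of at least two addresses. A \emph{task of the second kind} consists of a natural number and two addresses. We take the set of tasks as the set of colours of $c$.

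Suppose that the construction has been carried out below $\beta$. By (i) and \eqref{E.coherent}, $K_{\beta,n}$ contains $L_{\alpha,n}$ for all $\alpha\in P(\beta,n)$. So the $K_{\beta,n}$ increase with $n$, and their union is $D_\beta$. If $P(\beta,n)=P(\beta,n-1)$, then $K_{\beta,n}=K_{\beta,n-1}$ by (ii) and \eqref{E.coherent}. We claim that
\begin{equation}\label{E.horizontal}
K_{\beta,n-1}\subseteq K_{\beta,n}\text{ keeps }\cP_{\alpha,n}\qquad\text{if }e(\alpha,\beta)=n .
\end{equation}
Let $\beta'=\max P(\beta,n)$. If $\beta'=\alpha$, then $P(\alpha,n)=P(\beta,n-1)$. By (ii) and \eqref{E.coherent} the extension in question is $K_{\alpha,n}\subseteq L_{\alpha,n}$, and (i) applies. If $\beta'>\alpha$, then $\beta'=\max P(\beta,n-1)$, and $e(\alpha,\beta')=n$ by \eqref{E.coherent}. The extension is now $L_{\beta',n-1}\subseteq L_{\beta',n}$, and (iii) applies.

Let $L_{\beta,0}:=E\circ_kk(z_\beta)$, where $z_\beta$ is an indeterminate. Then $\Omega(L_{\beta,0}/E)$ is free on $dz_\beta$, and we let $\cP_{\beta,0}$ consist of the pair $(z_\beta,1/2)$. Now let $n\ge1$. If $P(\beta,n)=P(\beta,n-1)$, define $L_{\beta,n}$ by (ii). Otherwise let $\alpha$ satisfy $e(\alpha,\beta)=n$, and let $L_{\beta,n}$ be the ring $M$ which Lemma~\ref{L.onestep} gives for
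\[
F=K_{\beta,n-1},\quad K=K_{\beta,n},\quad L=L_{\beta,n-1},\quad\cQ=\cP_{\alpha,n},\quad\cP=\cP_{\beta,n-1}.
\]
If all addresses in the task $c(\alpha,\beta)$ have first coordinate less than $n$, we use the task as follows.

If it is of the first kind, read its first address as the $\alpha$-address of an element $h$, and the others as the $\beta$-addresses of elements $y,\bar f$. If $(y,h,\bar f)$ is admissible, use Lemma~\ref{L.onestep}\eqref{I.mark} and append the resulting semigroup to the list of promises.

If it is of the second kind, read it as a number $q$ and the $\beta$-addresses of elements $x$ and $a$. If $\cQ$ has a $q$-th semigroup, $x\in L\setminus F$ and $a\in F^*$, use Lemma~\ref{L.onestep}\eqref{I.relation} with these data.

In all other cases use only the first assertion of Lemma~\ref{L.onestep}. Finally, whether or not the ring has grown at step $n$, complete $\cP_{\beta,n}$ by adding the pair $(y,\frac12g(y/K_{\beta,n}))$ for each $y\notin K_{\beta,n}$ which has a $\beta$-address $(l,i)$ with $l,i\le n$. These gaps are positive by Lemma~\ref{L.gap}. Conditions (i)--(iii) hold. The direct limit $D_{\beta+1}$ of the $L_{\beta,n}$ contains the direct limit $D_\beta$ of the $K_{\beta,n}$, and the recursion continues.

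Let $D:=\bigcup_{\beta<\omega_1}D_\beta$. We have $g(z_\beta/K_{\beta,n})>1/2$ for all $n$. Thus $z_\beta\notin D_\beta$, and $|D|=\aleph_1$. Any $a\in D\setminus k$ lies in some $K_{\beta,n}$. If it commuted with $z_\beta$, then it would commute with $dz_\beta$, and $U=k+ka$ would show that $g(z_\beta/K_{\beta,n})\le1/2$. So the centre of $D$ is $k$, which proves \eqref{I.1}.

To prove \eqref{I.2}, let $S$ be an uncountable subsemigroup of $D^*$. There is an uncountable set $I$ of ordinals $\beta$ for which we can choose
\[
y_\beta\in S\cap(D_{\beta+1}\setminus D_\beta).
\]
Each $y_\beta$ eventually occurs in a pair of $\cP_{\beta,n}$. After shrinking $I$, we may assume that there are $\gamma>0$ and $l\in\bbN$ such that, for all $\beta\in I$, the list $\cP_{\beta,l}$ contains a pair $(y_\beta,\gamma_\beta)$ with $\gamma_\beta\ge\gamma$. We may also assume that the $y_\beta$ have a common $\beta$-address, with first coordinate at most $l$.

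Let $J$ be the set of $\beta\in I$ such that some $\cP_{\beta,n}$ has a semigroup contained in $S$. We claim that $J$ is uncountable. Fix $m>10/\gamma^2$, let $\alpha_1<\dots<\alpha_{3m}$ be elements of $I$, and put $f_j:=y_{\alpha_j}$. For large $n$ the ring $K_{\alpha_j,n}$ contains $f_1,\dots,f_{j-1}$, so $g(f_j/k(f_1,\dots,f_{j-1}))\ge\gamma$.

If $J$ were countable, there would be an uncountable $I'\subseteq I\setminus J$ and $l'\ge l$ such that $\bar f$ lies in $K_{\beta,l'}$ for all $\beta\in I'$, with $\beta$-addresses $(l',i_j)$ independent of $\beta$. Let $\tau$ be the task of the first kind which lists the common address of the $y_\beta$ twice and then the addresses of $\bar f$. By Lemma~\ref{L.colour} there are $\alpha<\beta$ in $I'$ with $c(\alpha,\beta)=\tau$ and $n:=e(\alpha,\beta)>l'$. Now $g(y_\beta/K_{\beta,n-1})>\gamma$ by (i), and $g(y_\alpha/K_{\beta,n-1})>\gamma$ by \eqref{E.horizontal}. So $(y_\beta,y_\alpha,\bar f)$ was admissible at this step, and the semigroup it generates was put in $\cP_{\beta,n}$. This semigroup lies in $S$, contrary to $\beta\notin J$. The claim follows.

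Let $a\in D^*$. There are an uncountable $J'\subseteq J$ and numbers $q$, $i$ and $l''\ge l$ such that, for all $\beta\in J'$, the $q$-th semigroup of $\cP_{\beta,l''}$ is contained in $S$, and $a$ lies in $K_{\beta,l''}$ and has $\beta$-address $(l'',i)$. Let $\tau'$ be the task of the second kind consisting of $q$, the common address of the $y_\beta$, and $(l'',i)$. By Lemma~\ref{L.colour} there are $\alpha<\beta$ in $J'$ with $c(\alpha,\beta)=\tau'$ and $e(\alpha,\beta)>l''$. At the corresponding step Lemma~\ref{L.onestep}\eqref{I.relation} was applied to a subsemigroup of $S$, to $x=y_\beta\in S$, and to $a$. Hence $a\in S$, and $S=D^*$.

Finally, a proper normal subgroup of $D^*$ is countable by \eqref{I.2}. Each of its elements has countably many conjugates and hence an uncountable centralizer, which is all of $D^*$ by \eqref{I.2}. This proves \eqref{I.3}.
\end{proof}

\begin{remark}
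The assumption that $k$ is algebraically closed, rather than merely infinite, enters through the eigenvector in the proof of Lemma~\ref{L.estimates}\eqref{I.bertini}. Our argument does not show that an arbitrary countable division ring, for instance the rational quaternions, embeds in a division ring whose multiplicative group is J\'onsson.
\end{remark}

\begin{remark}
The words used above have unbounded length, since they depend on the gaps of the elements involved and on the promises made so far. Is there an uncountable division ring $D$, and an integer $n$, such that every element of $D^*$ is a product of $n$ elements from any given uncountable subset of $D^*$? For abstract groups such examples are constructed in \cite{PoorRinot}.
\end{remark}

\end{document}
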